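\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{ex}[lemma]{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\CP{\mathbb{CP}}
\def\OO{\mathcal{O}}
\def\NN{\mathcal{N}}
\def\DD{\mathcal{D}}
\def\SO{\mathrm{SO}}
\def\SL{\mathrm{SL}}
\def\End{\mathrm{End}}
\def\Conf{\mathrm{Conf}}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title[Deformation classes of Willmore spheres]{Isotropic curves in the complex quadric\\
and the deformation classes of Willmore spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two Willmore spheres in $S^3$ can be joined by a path of Willmore spheres if and
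only if they have the same energy. In $S^4$ the same is true within each regular homotopy class,
and we list the energies that occur. Both results follow from the irreducibility of certain
varieties of immersed rational isotropic curves in the complex quadric. We also determine the
divisors that arise as umbilic divisors of minimal spheres with embedded planar ends in $\R^3$.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Let $S^m$ be the unit sphere of $\R^{m+1}$. A \textit{Willmore sphere} is an immersion
$\phi:S^2\to S^m$ which is critical for the energy $W(\phi)=\int(1+|H|^2)\,dA$. Two Willmore
spheres are in the same \textit{deformation class} if they are joined by a path of Willmore
spheres, continuous in the $C^\infty$ topology. In this paper we find all deformation classes for
$m=3$ and $m=4$. It turns out that the energy and the regular homotopy class are the only
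invariants.

\vskip0.1cm
The study of these moduli spaces was begun by Bryant \cite{Br1984,Br1988,Br2019}. He proved that
a Willmore sphere in $S^3$ has energy $4\pi n$ and is the compactification of a minimal sphere in
$\R^3$ with $n$ embedded planar ends. He described the moduli spaces for $n=4,6$ and excluded
$n=2,3,5,7$. Examples exist for all other $n$ (cf. \cite{Ku,PX,He}). Kusner and Schmitt \cite{KS}
expressed the moduli space through a determinantal variety and computed its dimension for even
$n\le 14$, and Michelat \cite{Mi} obtained restrictions on the ramification of the associated
algebraic curves. We know of no determination of the number of components for any $n\ge 8$. For
the classification of Willmore spheres in $S^4$, see Ejiri \cite{Ej}, Musso \cite{Mu} and
Montiel \cite{Mo}. For higher codimension, which we do not treat, see \cite{MPW}.

\vskip0.1cm
Our approach is suggested by the work of Musso and Nicolodi \cite{MN}. They replace a surface by
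an isotropic curve in the quadric $\Q_3$, and they encode the curve, up to congruence, by a
meromorphic projective structure and a quartic differential. We use these invariants as
coordinates on the moduli space. For an immersed rational curve their poles are the umbilics of
the minimal surface. By a theorem of Rybnikov \cite{Ry}, which completes work of Feigin, Frenkel
and Reshetikhin \cite{FFR,Fr}, the admissible polar parts are the joint eigenvalues of the Gaudin
Hamiltonians. A splitting of the moduli space would therefore give a projection that commutes with
these Hamiltonians and depends rationally on the umbilics. We show that such a projection is
constant, and then that it is trivial.

\vskip0.1cm
\noindent\textit{Description of results}. Section \ref{s:pre} recalls the Klein correspondence
and the relation between isotropic curves, minimal spheres and Willmore spheres.

Section \ref{s:inv} deals with the differential invariants of an isotropic curve.
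Theorem \ref{thm:gaudin} is the known result on the Gaudin model, stated in terms of curves. From
it we deduce Theorem \ref{thm:umbilics}, which characterizes the umbilic divisors of minimal
spheres with planar ends and counts the surfaces having a given divisor.

Section \ref{s:irr} contains the main argument. In Theorem \ref{thm:irr} we prove that the
isotropic immersions $\CP^1\to\Q_3$ of degree $n$ form a smooth irreducible variety of dimension
$n+6$, for all $n\ge4$, $n\ne5,7$. We prove the analogous statement for $\Q_4$.

Section \ref{s:willmore} is devoted to Willmore spheres. By Theorem \ref{thm:willmore}, each
nonempty energy level in $S^3$ is a single deformation class. In $S^4$, the regular homotopy class
with self-intersection number $q$ contains exactly one deformation class of energy $4\pi n$ when
$n=|q|+1$ or $n\ge 2|q|+4$, and it contains no other Willmore spheres.

\section{Preliminaries}\label{s:pre}

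\subsection{The Klein correspondence}\label{ss:klein}
The exterior product defines a nondegenerate symmetric form $\la\,,\ra$ on $\bigwedge^2\C^4$. Its
null quadric $\Q_4$ is the Grassmannian of 2-planes of $\C^4$. The planes which are Lagrangian for
a fixed symplectic form $\omega$ make up a smooth hyperplane section $\Q_3$. From now on
$m\in\{3,4\}$, and we regard $\Q_m$ as the null quadric of $\C^{m+2}$. The groups
$G_3=\mathrm{Sp}(\omega)$ and $G_4=\SL(4,\C)$ are connected, have dimensions $10$ and $15$, and
act transitively on $\Q_3$ and $\Q_4$. Two maps into $\Q_m$ are \textit{congruent} if they differ
by an element of $G_m$. No reparametrization is allowed here.

A holomorphic map $f:\CP^1\to\Q_m$ of degree $n\ge1$ is given by a nowhere vanishing section
$\Gamma$ of $\OO(n)\otimes\C^{m+2}$ with $\la\Gamma,\Gamma\ra=0$. It is \textit{isotropic} if
$\la\Gamma',\Gamma'\ra=0$, where primes denote derivatives in a local coordinate $t$. In this case
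$\Gamma''$ is orthogonal to $\Gamma$ and $\Gamma'$, so that
\[
 w_f=\la\Gamma'',\Gamma''\ra\,dt^4
\]
is a well-defined section of $\OO(2n-8)$. We call $f$ \textit{nondegenerate} if
$w_f\not\equiv0$. This forces $n\ge4$.

View $f$ as a rank two subbundle $P$ of the trivial bundle $\C^4$. Isotropy means that
$df:P\to\C^4/P$ has rank at most one. Its kernel extends across the branch points to a holomorphic
curve $f^\sharp=[F]:\CP^1\to\CP^3$, the \textit{associate} of $f$, and $F'$ lies in $P$. If
$f^\sharp$ is not constant, then $f=[F\wedge F']$, and
\begin{equation}\label{wr}
 (F\wedge F')''\wedge(F\wedge F')''=2\,F\wedge F'\wedge F''\wedge F'''.
\end{equation}
Hence $f$ is degenerate exactly when it lies in a projective plane contained in $\Q_4$. Moreover,
$f\mapsto f^\sharp$ is a bijection from nondegenerate isotropic curves in $\Q_4$ to linearly full
curves in $\CP^3$. The curve $f$ lies in $\Q_3$ if and only if $f^\sharp$ is a \textit{Legendre
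curve}, that is, $\omega(F,F')=0$. A degenerate isotropic immersion into $\Q_3$ lies in a line, so
it has degree one.

Let $0=a_0<a_1<a_2<a_3$ be the orders at $p$ of the nonzero linear combinations of the components
of $F$, where $F(p)\neq0$. Put $r_j(p)=a_j-a_{j-1}-1$ and $R_j=\sum_p r_j(p)\,p$. Let $d_1$,
$d_2=n$, $d_3$ be the degrees of $f^\sharp$, of $f$, and of the curve of osculating planes of
$f^\sharp$, and put $d_0=d_4=0$. The following facts are classical (cf. \cite{Br2019}). The
divisor $R_2$ is the branch divisor of $f$. For Legendre curves, $R_1=R_3$. The Pl\"ucker formulae
read $\deg R_j=2d_j-d_{j-1}-d_{j+1}-2$.

Suppose now that $f$ is a nondegenerate immersion, so that $R_2=0$. Then there is an integer
$\ell$ such that
\begin{equation}\label{pl}
 \begin{aligned}
 d_1&=n-1+\ell, &\qquad \deg R_1&=n-4+2\ell,\\
 d_3&=n-1-\ell, &\qquad \deg R_3&=n-4-2\ell.
 \end{aligned}
\end{equation}
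The Wronskian of $F$ has divisor $3R_1+R_3$, and $F\wedge F'$ has divisor $R_1$. So \eqref{wr}
gives
\begin{equation}\label{divw}
 \operatorname{div}w_f=R_1+R_3.
\end{equation}
For an immersion, $df$ has rank one everywhere. Thus $f^\sharp$ depends continuously on $f$, and
$\ell$ is locally constant.

\begin{defn}
We denote by $\NN_n$ the space of nondegenerate isotropic immersions $\CP^1\to\Q_3$ of degree
$n$. We denote by $\NN_{n,\ell}$ the space of nondegenerate isotropic immersions $\CP^1\to\Q_4$
with invariants $n$ and $\ell$.
\end{defn}

\subsection{Minimal spheres with planar ends}\label{ss:min}
Choose coordinates $(x_0,x,x_\infty)\in\C\oplus\C^m\oplus\C$ in which the quadratic form is
$x\cdot x-x_0x_\infty$. The hyperplane $\mathcal A=\{x_0=0\}$ is tangent to $\Q_m$ at
$P_\infty=[0,0,1]$.

Let $\Phi$ be a $\C^m$-valued meromorphic function on $\CP^1$ with $\Phi'\cdot\Phi'=0$. Assume
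that $\Phi$ has exactly $n$ poles, all simple, and is an immersion elsewhere. We call
$\mathrm{Re}\,\Phi$ a \textit{minimal sphere with $n$ planar ends}. These are precisely the
complete minimal immersions of genus zero and finite total curvature whose ends are all embedded
and planar (cf. \cite{Br1984,Mo}).

\begin{lemma}\label{l:chart}
The formula $f=[1,\Phi,\Phi\cdot\Phi]$ identifies the functions $\Phi$ as above with the isotropic
immersions of degree $n$ that are transverse to $\mathcal A$. Every isotropic immersion is
congruent to one that is transverse to $\mathcal A$.
\end{lemma}

\begin{proof}
At a pole, $\Phi=v/t+O(1)$ with $v\ne0$ and $v\cdot v=0$. Thus $t\,(1,\Phi,\Phi\cdot\Phi)$ is
holomorphic and nonzero at $t=0$, and $f$ meets $\mathcal A$ transversally there. Conversely, a
curve transverse to $\mathcal A$ avoids $P_\infty$. So $x/x_0$ has a simple pole at each of the
$n$ points of intersection.

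Let $T_t$ be the tangent line of an isotropic immersion at $t$. The tangent hyperplane $P^\perp$
fails to be transverse at $t$ exactly when $P\in\Q_m\cap T_t^\perp$, and this set has dimension
$m-2$. So some $P\in\Q_m$ avoids all these sets, and $G_m$ can move it to $P_\infty$.
\end{proof}

Let $m=3$ and $n\ge2$, and let $\nu$ be the unit normal of $\mathrm{Re}\,\Phi$. Up to a constant,
the Hopf differential is $Q=(\Phi''\cdot\nu)\,dt^2$, and $Q^2=(\Phi''\cdot\Phi'')\,dt^4$. Since
$w_f=x_0^2\,Q^2$, equation \eqref{divw} gives
\begin{equation}\label{umb}
 R_1=\operatorname{div}Q+(\text{sum of the ends}).
\end{equation}

\begin{defn}
We call \eqref{umb} the \textit{umbilic divisor} of the minimal sphere. It is effective of degree
$n-4$, and away from the ends it counts the umbilics with multiplicity. Following \cite{MN}, but
keeping the parametrization fixed, we say that two minimal spheres are in the same
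\textit{Goursat class} if their isotropic curves are congruent.
\end{defn}

\subsection{Willmore spheres}\label{ss:will}
Let $\phi_\Phi$ be the composition of $\mathrm{Re}\,\Phi$ with a fixed inverse stereographic
projection $\R^m\to S^m$. It extends to a conformal Willmore immersion of $\CP^1$ with energy
$4\pi n$ (cf. \cite{Br1984,Mo}).

The map $\phi_\Phi$ depends continuously on $\Phi$ in the $C^\infty$ topology. Indeed, near a pole
$z$ write $\Phi=v/\zeta+h(\zeta)$, where $\zeta=t-z$, and put $u=\mathrm{Re}\,h$. The data $z$,
$v$, $h$ vary analytically with $\Phi$, and
\[
 \frac{\mathrm{Re}\,\Phi}{|\mathrm{Re}\,\Phi|^2}=
 \frac{\mathrm{Re}(v\bar\zeta)+|\zeta|^2u}
 {\frac12|v|^2+2\,\mathrm{Re}(v\bar\zeta)\cdot u+|\zeta|^2|u|^2}.
\]

For an immersion $S^2\to S^4$, let $q$ be half the Euler number of the normal bundle. Up to sign,
$q$ is the self-intersection number, and it classifies immersions up to regular homotopy
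\cite{Sm1}. We shall use the following results on a conformal Willmore immersion
$\phi:\CP^1\to S^m$.

\vskip0.1cm
\noindent$\bullet$ (Bryant \cite{Br1984}) If $m=3$, then $\phi=A\,\phi_\Phi$ for some $\Phi$ and
some $A\in\SO(4)$.

\vskip0.1cm
\noindent$\bullet$ (Montiel \cite{Mo}) If $m=4$, then $W(\phi)=4\pi n$ for an integer
$n\ge|q|+1$. If $n>|q|+1$, then $\phi=A\,\phi_\Phi$ for some $\Phi$ and some $A\in\SO(5)$. If
$n=|q|+1$, then $\phi$ or $-\phi$ equals $\pi\circ h$, where $h:\CP^1\to\CP^3$ is holomorphic and
$\pi:\CP^3\to S^4$ is the twistor fibration. Conversely, every immersion $\pm\,\pi\circ h$ is a
Willmore sphere of energy $4\pi(|q|+1)$ (see also \cite{Fri}).

\section{The differential invariants of an isotropic curve}\label{s:inv}

\subsection{The fourth order operator}
Let $f$ be a nondegenerate isotropic curve, and let $t$ be the affine coordinate of $\CP^1$. Away
from the ramification points, $f^\sharp$ has a local lift $Y$ with $\det(Y,Y',Y'',Y''')$ constant.
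This lift is unique up to a constant factor. Its components span the kernel of an operator
\begin{equation}\label{op}
 \DD_f=\partial^4+a\,\partial^2+b\,\partial+c,\qquad \partial=d/dt,
\end{equation}
whose coefficients are rational functions. Put
\[
 (Y_0,Y_1,Y_2,Y_3)=(Y,\,Y',\,Y'',\,Y'''+aY').
\]
Let $J=(J_{ij})_{0\le i,j\le3}$ be the skew-symmetric matrix whose only nonzero entries above the
diagonal are $J_{03}=1$ and $J_{12}=-1$.

\begin{lemma}\label{l:op}
The operator $\DD_f$ determines $f:\CP^1\to\Q_m$ up to congruence. If $m=3$, then $b=a'$.
Conversely, suppose that $b=a'$, and let $Y$ be a $\C^4$-valued solution of $\DD_fY=0$ such that
$\omega(Y_i,Y_j)=J_{ij}$ at one point. Then $[Y]$ is a Legendre curve.
\end{lemma}

\begin{proof}
Two curves with the same operator have lifts related by an element $g\in\mathrm{GL}(4,\C)$. This
settles the case $m=4$. In general,
\begin{equation}\label{frame}
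 Y_0'=Y_1,\quad Y_1'=Y_2,\quad Y_2'=Y_3-aY_1,\quad Y_3'=(a'-b)Y_1-cY_0.
\end{equation}
Let $m=3$ and $g_{ij}=\omega(Y_i,Y_j)$. Differentiating $g_{01}=0$ twice gives $g_{02}=0$ and
$g_{12}=-g_{03}$. The Pfaffian of $(g_{ij})$ is a nonzero constant, and therefore so is
$\kappa=g_{03}$. Three further differentiations give $g_{13}=0$, $g_{23}=0$ and
$(a'-b)\kappa=0$. Thus $b=a'$ and $(g_{ij})=\kappa J$. It follows that $g$ preserves $\omega$ up
to a factor, so a multiple of $g$ lies in $G_3$.

Conversely, if $b=a'$, then \eqref{frame} gives a linear differential system for $(g_{ij})$, and
the constant matrix $J$ is a solution. So $g_{01}$ vanishes identically.
\end{proof}

\begin{remark}
For $m=3$, the function $a/10$ defines a meromorphic projective structure, and
$(c-\frac3{10}a''-\frac9{100}a^2)\,dt^4$ is a quartic differential. These are the classical forms
of the two invariants constructed in \cite{MN} by moving frames. Prescribing them is the same as
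prescribing $\DD_f$.
\end{remark}

\subsection{The Gaudin correspondence}
Let $\mathfrak g_3=\mathfrak{so}(5,\C)$ and $\mathfrak g_4=\mathfrak{sl}(4,\C)$. These are the
Langlands duals of the Lie algebras of $G_3$ and $G_4$. Number the fundamental weights $\varpi_j$
so that $\varpi_1$ is the highest weight of the standard representation. The \textit{weight} of a
nondegenerate isotropic curve at $p$ is
\[
 r_1(p)\varpi_1+r_2(p)\varpi_2\quad(m=3),\qquad
 r_1(p)\varpi_1+r_2(p)\varpi_2+r_3(p)\varpi_3\quad(m=4).
\]

Fix dominant integral weights $\lambda_1,\dots,\lambda_s$ of $\mathfrak g_m$, with irreducible
modules $V_{\lambda_i}$, and put
\[
 M=(V_{\lambda_1}\otimes\dots\otimes V_{\lambda_s})^{\mathfrak g_m}.
\]
Let $\Conf_s\subset\C^s$ be the set of points $z$ with distinct coordinates. Its ring of regular
functions is $\mathcal R=\C[z_i,(z_i-z_j)^{-1}]$. Let $\Omega_{ij}\in\End(M)$ be the action of the
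Casimir tensor on the factors $i$ and $j$. The \textit{Gaudin Hamiltonians} are
\[
 H_i(z)=\sum_{j\ne i}\frac{\Omega_{ij}}{z_i-z_j},\qquad i=1,\dots,s.
\]
The following is the known result on which we rely.

\begin{thmx}[\cite{FFR,Fr,Ry}]\label{thm:gaudin}
There are three $\End(M)$-valued functions $\hat a$, $\hat b$, $\hat c$ of $(t,z)$, each a finite
sum of terms $B(z)(t-z_i)^{-j}$ with $j\ge1$ and $B\in\End(M)\otimes\mathcal R$, such that the
following hold for every $z\in\Conf_s$.
\begin{enumerate}
\item The coefficients $B(z)$ commute with each other and with the $H_i(z)$.
\item The joint eigenvalues $(a(t),b(t),c(t))$ of $(\hat a,\hat b,\hat c)$ are exactly the
coefficients of the operators $\DD_f$, where $f:\CP^1\to\Q_m$ runs over the nondegenerate
isotropic curves of weight $\lambda_i$ at $z_i$ and weight zero at all other points.
\item If $z$ is real, there are $\dim M$ distinct joint eigenvalues.
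\end{enumerate}
\end{thmx}

\begin{remark}
In \cite{Fr,Ry} the result is stated in terms of opers, and the translation is as follows. An oper
for the adjoint group of $G_4$ is an operator of the form \eqref{op}. An oper for the adjoint
group of $G_3$ is such an operator with $b=a'$. The coefficients $a,b,c$ and the canonical
coordinates of the oper are differential polynomials in one another. An oper has a regular
singularity with trivial monodromy and weight $\lambda$ at $p$ exactly when the ratios of its
solutions are meromorphic at $p$ and define a curve of weight $\lambda$ there.

The Gaudin algebra is constructed in \cite{FFR}. Its generators are polynomials in the operators
$\sum_i x^{(i)}(t-z_i)^{-j}$, $x\in\mathfrak g_m$, and this gives the stated dependence on $z$.
Its joint eigenvalues are opers with trivial monodromy by \cite{Fr}. The converse and (3) are
proved in \cite{Ry}; for (3) see also \cite{HKRW}. We use the case of weight zero at infinity.
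Some conventions replace each $\lambda_i$ by its dual. This does not affect the statement, because
the Chevalley involution preserves the Casimir tensor. For $\mathfrak{sl}_N$, the correspondence
is due to Mukhin, Tarasov and Varchenko \cite{MTV}.
\end{remark}

\subsection{Minimal spheres with prescribed umbilics}
Let $D=k_1p_1+\dots+k_sp_s$ be an effective divisor of degree $k$ on $\CP^1$, where the $p_i$ are
distinct and $k_1\ge\dots\ge k_s\ge1$. If $D=0$, put $k_1=0$. Let $\mathcal H_j$ be the space of
harmonic polynomials of degree $j$ on $\C^5$, and put
\[
 \mu(D)=\dim\,(\mathcal H_{k_1}\otimes\dots\otimes\mathcal H_{k_s})^{\SO(5,\C)}.
\]

\begin{thmx}\label{thm:umbilics}
The divisor $D$ is the umbilic divisor of a nonflat minimal sphere with planar ends in $\R^3$ if
and only if one of the following holds:
\begin{enumerate}
\item $k$ is even and $2k_1\le k$;
\item $k$ is odd, $s\ge5$ and $2k_1\le k-3$.
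\end{enumerate}
Such a surface has $k+4$ ends. The surfaces with umbilic divisor $D$ fall into at most $\mu(D)$
Goursat classes. There are exactly $\mu(D)$ classes if the points $p_i$ lie on a circle, or if
they are generic.
\end{thmx}

\begin{proof}
By Lemma \ref{l:chart} and \eqref{umb}, the Goursat classes in question correspond to the
congruence classes of nondegenerate isotropic curves in $\Q_3$ with $R_1=D$ and $R_2=0$. After a
M\"obius transformation we may assume that the $p_i$ are finite, and that they are real if they
lie on a circle. Apply Theorem \ref{thm:gaudin} with $\lambda_i=k_i\varpi_1$, so that
$V_{\lambda_i}=\mathcal H_{k_i}$. By Lemma \ref{l:op}, the number of classes is the number of
joint eigenvalues. This number is at most $\mu(D)$, and it is positive whenever $\mu(D)>0$. It
equals $\mu(D)$ on a Zariski open subset of $\Conf_s$ that contains the real points.

It remains to decide when $\mu(D)>0$. The module $\mathcal H_j$ is the part of degree $j$ of the
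coordinate ring of the null cone $\mathcal C\subset\C^5$. So $\mu(D)$ is the dimension of the
space of invariants of multidegree $(k_1,\dots,k_s)$ in the integral domain $\C[\mathcal C^s]$.
Since $\SO(5,\C)$ is reductive, these invariants extend to $(\C^5)^s$. By the first fundamental
theorem \cite{GW}, they are spanned by products of inner products $\la x_i,x_j\ra$ and at most one
determinant of five of the $x_i$. On $\mathcal C^s$ the functions $\la x_i,x_i\ra$ vanish, and the
other generators do not.

Thus, for even $k$, we have $\mu(D)>0$ exactly when $(k_i)$ is the degree sequence of a loopless
multigraph. For odd $k$, the same must be true after five of the $k_i$ are lowered by one. A
sequence of nonnegative integers with even sum is such a degree sequence if and only if no term
exceeds half the sum. This gives (1) and the necessity of (2).

If (2) holds, lower $k_1,\dots,k_5$. Then $2(k_1-1)\le k-5$. If $s\ge6$, we also have
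$k\ge6k_6+1$, because $k$ is odd, and hence $2k_6\le k-5$. So (2) is sufficient.
\end{proof}

\begin{remark}
In terms of self-dual spaces of polynomials, the count of Legendre curves with given ramification
by invariants of $\mathfrak{so}(5,\C)$ appears in Lu, Mukhin and Varchenko \cite{LMV2}. The
necessity of the two bounds on $k_1$ was shown by Michelat \cite{Mi}.
\end{remark}

\begin{ex}\label{ex:count}
For $n-4$ simple umbilics in general position, the number of Goursat classes is the dimension of
the space of invariants in $(\C^5)^{\otimes(n-4)}$:
\[
\begin{array}{c|cccccccccc}
n&4&5&6&7&8&9&10&11&12&13\\ \hline
\mu&1&0&1&0&3&1&15&15&105&190
\end{array}
\]
The two zeros recover Bryant's exclusion of five and seven ends. The entry for $n=9$ comes from
the determinant of $\C^5$: any five distinct points form the umbilic divisor of exactly one
Goursat class.

For the fifth roots of unity, this class is given by
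\[
 (F_0,F_1,F_2,F_3)=(1+4t^5,\ 2t+3t^6,\ 3t^2+2t^7,\ 4t^3+t^8).
\]
Indeed, $F_0F_3'-F_0'F_3=2(F_1F_2'-F_1'F_2)=12\,t^2(1-t^5)^2$, so $[F]$ is a Legendre curve for a
suitable symplectic form. Also $tF'=4F$ when $t^5=1$. The Pl\"ucker formulae then give $R_2=0$ and
$n=9$. The entries for $n=8,9$ disagree with the uniqueness and nonexistence statements of
\cite{Mi}. Surfaces with nine ends were already confirmed to exist in \cite{He}.
\end{ex}

\section{The variety of isotropic immersions}\label{s:irr}

\subsection{The spectral variety}\label{ss:spec}
In this subsection there are $k$ weights. For $m=3$, each $V_{\lambda_i}$ is $\C^5$. For $m=4$,
each $V_{\lambda_i}$ is $\C^4$ or its dual. We assume that $M\ne0$. Let $B_1,\dots,B_N$ be the
coefficients occurring in Theorem \ref{thm:gaudin}. The \textit{spectral variety} is
\[
 X=\{(z,\beta)\in\Conf_k\times\C^N \mid \beta \text{ is a joint eigenvalue of }
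 B_1(z),\dots,B_N(z)\}.
\]

\begin{prop}\label{p:conn}
The spectral variety $X$ is path connected.
\end{prop}

\begin{proof}
We first record two facts of representation theory. The first is well known (cf. \cite{LMV1}), and
we include the short argument.

\begin{lemma}\label{l:simple}
There are real numbers $c_i$ such that $H(z)=\sum_i c_iz_iH_i(z)$ has simple spectrum for all $z$
in a nonempty Zariski open subset of $\Conf_k$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{l:simple}]
Put $z_i=T^i$ and let $T\to\infty$. Then $z_iH_i(z)$ tends to $L_i=\sum_{j<i}\Omega_{ij}$. Up to
an additive constant, $2L_i$ is the Casimir operator of the first $i$ factors minus that of the
first $i-1$ factors.

Let $V_\nu$ be an irreducible summand of the product of the first $i-1$ factors. We claim that
$V_\nu\otimes V_{\lambda_i}$ is multiplicity free and that the Casimir operator separates its
summands. For $\mathfrak{sl}(4,\C)$ the summands have highest weights $\nu+\epsilon_j$, or
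$\nu-\epsilon_j$ in the dual case. Up to a common constant, their Casimir eigenvalues are the
distinct numbers $2(\nu+\rho)_j$, or their negatives. For $\mathfrak{so}(5,\C)$, write
$\nu=(\nu_1,\nu_2)$ with $\nu_1\ge\nu_2\ge0$. The possible highest weights are $\nu+\epsilon_1$,
$\nu+\epsilon_2$, $\nu$, $\nu-\epsilon_2$, $\nu-\epsilon_1$, and the third and fourth occur only
if $\nu_2>0$. Their Casimir eigenvalues exceed that of $\nu$ by
\[
 2\nu_1+4,\quad 2\nu_2+2,\quad 0,\quad -2\nu_2,\quad -2\nu_1-2.
\]
Those which occur are distinct, and the claim follows.

Decomposing the tensor product one factor at a time, we obtain a basis of $M$ made of joint
eigenvectors of the $L_i$ with distinct joint eigenvalues. So some real combination $\sum c_iL_i$
has simple spectrum. The discriminant of $H(z)$ is therefore not identically zero.
\end{proof}

\begin{lemma}\label{l:brauer}
The operators $\Omega_{ij}$ and the identity generate $\End(M)$.
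\end{lemma}

\begin{proof}[Proof of Lemma \ref{l:brauer}]
Let $\sigma$ denote the transposition of two factors, and let $\gamma$ denote contraction followed
by insertion of the invariant tensor. On $\C^5\otimes\C^5$, the Casimir tensor is a multiple of
$\sigma-\gamma$. This operator has the distinct eigenvalues $1,-1,-4$ on the three irreducible
summands, so $\sigma$ and $\gamma$ are polynomials in it. For $\mathfrak{sl}(4,\C)$, the Casimir
tensor is a multiple of $\sigma-\frac14$ on two factors of the same kind, and of
$\frac14-\gamma$ on two factors in duality.

These transpositions and contractions generate the commutant of $\mathrm O(5,\C)$, respectively of
$\mathrm{GL}(4,\C)$, on the whole tensor product (see \cite{GW} and \cite{BCHLLS}). Each of these
two groups is generated by its subgroup of determinant one and by scalar matrices, and the latter
act on the tensor product by scalars. So this commutant is also the commutant of $\mathfrak g_m$.
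By complete reducibility, it restricts onto $\End(M)$.
\end{proof}

Let $\mathcal B\subset\End(M)\otimes\mathcal R$ be the $\mathcal R$-algebra generated by the
identity and the $B_j$. It is commutative and finite over $\mathcal R$. The $\mathcal B$-module
$M\otimes\mathcal R$ is faithful and finitely generated. By Nakayama's lemma, its quotient by any
maximal ideal of $\mathcal B$ is nonzero. So every character of $\mathcal B$ comes from a joint
eigenvalue at some $z$, and $X$ is the maximal spectrum of $\mathcal B$.

A complex algebraic set that is connected in the Zariski topology is path connected. Hence it
suffices to show that every idempotent $\Pi\in\mathcal B$ is $0$ or $1$. We regard $\Pi$ as a
matrix of rational functions of $z$, with poles at most along the hyperplanes $z_i=z_j$. It
commutes with each $H_i(z)$.

Give $M$ the Hermitian product induced by products on the factors that are invariant under the
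compact form of $\mathfrak g_m$. The $\Omega_{ij}$ are then self-adjoint, and so is $H(z)$ for
real $z$. By Lemma \ref{l:simple}, $H(z)$ has simple spectrum for a dense set of $z\in\R^k$. At
such points $\Pi(z)$ is a sum of spectral projections of $H(z)$, so it is an orthogonal
projection. By continuity,
\begin{equation}\label{bound}
 \|\Pi(z)\|\le1\qquad\text{for all } z\in\R^k\cap\Conf_k.
\end{equation}

Write an entry of $\Pi$ in lowest terms, and suppose that $z_i-z_j$ divides the denominator. The
real points of the hyperplane $z_i=z_j$ are Zariski dense in it. So the numerator is nonzero at
one of them, and near that point the entry is unbounded on $\R^k\cap\Conf_k$. This contradicts
\eqref{bound}. Thus $\Pi$ is a polynomial in $z$. Being bounded on $\R^k$, it is constant.

Taking residues in $[\Pi,H_i(z)]=0$, we find that $\Pi$ commutes with every $\Omega_{ij}$. By
Lemma \ref{l:brauer}, $\Pi$ is a scalar. Hence it is $0$ or $1$.
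\end{proof}

\subsection{Irreducibility}
We come to the central result of the paper.

\begin{thmx}\label{thm:irr}
\begin{enumerate}
\item The space $\NN_n$ is nonempty if and only if $n\ge4$ and $n\ne5,7$. In that case it is a
smooth irreducible quasi-projective variety of dimension $n+6$.
\item The space $\NN_{n,\ell}$ is nonempty if and only if $n\ge2|\ell|+4$. In that case it is a
smooth irreducible quasi-projective variety of dimension $2n+7$.
\end{enumerate}
\end{thmx}

\begin{proof}
The condition in (1) follows from Theorem \ref{thm:umbilics} and Lemma \ref{l:chart}. The
condition in (2) is necessary by \eqref{pl}. If it holds, the tensor product of $n-4+2\ell$ copies
of $\C^4$ and $n-4-2\ell$ copies of its dual contains a nonzero invariant, made of pairings and
$|\ell|$ determinants. Theorem \ref{thm:gaudin} and the Pl\"ucker formulae then give an element of
$\NN_{n,\ell}$.

Let $\NN$ be one of these nonempty spaces. Put $k=n-4$ if $m=3$, and $k=2n-8$ if $m=4$. In both
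cases the asserted dimension is $\dim G_m+k$. The rest of the proof consists of three steps.

\vskip0.1cm
\noindent{\bf Step I}.\, \textit{$\NN$ is smooth of pure dimension $\dim G_m+k$.}

Let $C$ be the set of nowhere vanishing sections $\Gamma$ of $\OO(n)\otimes\C^{m+2}$ with
$\la\Gamma,\Gamma\ra=0$. Let $E_1$ be the line bundle spanned by $\Gamma$. The bundle $E_1^\perp$
has degree $-n$ and is a subbundle of a trivial bundle. So its summands have degrees between $-n$
and $0$, and $H^1(E_1^\perp(n))=0$. Consequently $v\mapsto\la v,\Gamma\ra$ maps
$H^0(\OO(n))\otimes\C^{m+2}$ onto $H^0(\OO(2n))$. Hence $C$ is smooth of dimension $m(n+1)+1$,
with tangent space $H^0(E_1^\perp(n))$.

The isotropic curves are the zeros of the map $C\to H^0(\OO(2n-4))$,
$\Gamma\mapsto\la\Gamma',\Gamma'\ra\,dt^2$. Those belonging to $\NN$ form an open subset of the
zero set. Since $m(n+1)-(2n-3)=\dim G_m+k$, it suffices to prove that
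\[
 \Lambda:H^0(E_1^\perp(n))\to H^0(\OO(2n-4)),\qquad \Lambda(v)=\la v',\Gamma'\ra\,dt^2,
\]
is onto when $[\Gamma]\in\NN$.

As $[\Gamma]$ is an immersion, $\Gamma$ and $\Gamma'$ span a totally null subbundle $E_2$ of rank
two, with $(E_2/E_1)(n)\cong\OO(2)$. The bundle $E=E_2^\perp/E_2$ has rank $m-2$ and degree zero.
The class of $\Gamma''$ is a section $\varrho$ of $E(n-4)$ with $\la\varrho,\varrho\ra=w_f$. Let
$D_0$ be the zero divisor of $\varrho$. Since $w_f\not\equiv0$ vanishes on $2D_0$, we have
$\deg D_0\le n-4$.

For a section $v$ of $E_2^\perp(n)$, we have $\la v',\Gamma'\ra=-\la v,\Gamma''\ra$. So on this
subbundle $\Lambda$ is given by a surjective bundle map
\[
 E_2^\perp(n)\to\OO(2n-4)(-D_0).
\]
Its kernel is filtered by $\OO$, $\OO(2)$ and, if $m=4$, a line bundle of degree $4+\deg D_0$.
Thus the kernel has no first cohomology, and neither does the target. We draw two conclusions.
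First, the image of $\Lambda$ contains every section that vanishes on $D_0$. Second,
$H^1(E_2^\perp(n))=0$, so that $v\mapsto h=\la v,\Gamma'\ra$ maps $H^0(E_1^\perp(n))$ onto
$H^0(\OO(2n-2))$.

Let $t$ be centered at a point of multiplicity $j$ in $D_0$. Then
$\Gamma''\equiv\alpha\Gamma'+\beta\Gamma$ modulo $t^j$, for some holomorphic functions $\alpha$
and $\beta$. Hence
\[
 \la v',\Gamma'\ra=h'-\la v,\Gamma''\ra\equiv h'-\alpha h\pmod{t^j}.
\]
The right hand side takes any prescribed value if the first $j+1$ Taylor coefficients of $h$ are
suitably chosen. Summing over the points of $D_0$, this imposes at most $2\deg D_0\le2n-8$ jet
conditions on a section of $\OO(2n-2)$, and these can be met simultaneously. So $\Lambda$ is also
onto modulo the sections vanishing on $D_0$. This completes Step I.

\vskip0.1cm
\noindent{\bf Step II}.\, \textit{Let $\NN^\circ\subset\NN$ be the set of curves with $k$ distinct
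ramification points, all finite. Then $\NN^\circ$ is dense in $\NN$.}

By \eqref{divw}, the morphism $f\mapsto\operatorname{div}w_f=R_1+R_3$ takes values in an
irreducible projective variety $Z$ of dimension $k$. For $m=4$, $Z$ is the space of effective
divisors of degree $2n-8$. For $m=3$, it is the subvariety of divisors of the form $2D$.

A divisor splits as $R_1+R_3$ in only finitely many ways. By Theorem \ref{thm:gaudin}, applied in
a suitable affine coordinate, and by Lemma \ref{l:op}, each fiber of our morphism is a finite
union of $G_m$-orbits. So the fibers have dimension at most $\dim G_m$. The set
$\NN\setminus\NN^\circ$ is the preimage of a proper closed subset of $Z$, and therefore has
dimension less than $\dim G_m+k$. By Step I, it is nowhere dense.

\vskip0.1cm
\noindent{\bf Step III}.\, \textit{Any two elements of $\NN^\circ$ are joined by a path in $\NN$.}

If $m=3$, a curve in $\NN^\circ$ has weight $\varpi_1$ at each of its ramification points. If
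$m=4$, it has weight $\varpi_1$ at $n-4+2\ell$ points and weight $\varpi_3$ at the others. Order
the points, with those of weight $\varpi_1$ first. By Theorem \ref{thm:gaudin}, the curve then
defines a point of the corresponding spectral variety $X$. Conversely, by the Pl\"ucker formulae,
each point of $X$ gives the operator of a curve in $\NN^\circ$.

By Proposition \ref{p:conn}, the points defined by two given curves are joined by a path in $X$.
This gives a continuous family of operators $\DD_\tau$, $0\le\tau\le1$, with singular points
$z_i(\tau)$. Choose $t_0\in\C$ different from all the $z_i(\tau)$. Fix a basis of $\C^4$, whose
Gram matrix for $\omega$ is $J$ if $m=3$. Let $Y_\tau$ be the solution of $\DD_\tau Y=0$ near
$t_0$ whose frame $(Y_0,\dots,Y_3)$ at $t_0$ is this basis. By Lemma \ref{l:op},
$[Y_\tau\wedge Y_\tau']$ is the germ of a curve $f_\tau\in\NN$ with operator $\DD_\tau$. These
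germs depend continuously on $\tau$, uniformly on a disk around $t_0$.

We claim that $f_\tau$ is continuous in $\NN$. Let $\tau_j\to\tau$, and represent $f_{\tau_j}$ by
a section $\Gamma_j$ of $\OO(n)\otimes\C^{m+2}$ of norm one. Any limit $\Gamma$ of a subsequence
is nonzero and is proportional to $Y_\tau\wedge Y_\tau'$ near $t_0$. So $[\Gamma]=f_\tau$ away
from the zeros of $\Gamma$. Since $f_\tau$ has degree exactly $n$, the section $\Gamma$ has no
zeros. This proves the claim.

Finally, $f_0$ and $f_1$ are congruent to the two given curves by Lemma \ref{l:op}, and $G_m$ is
connected. This completes Step III.

\vskip0.1cm
By Steps II and III, $\NN$ is connected. By Step I it is smooth, and hence irreducible.
\end{proof}

\section{Deformation classes of Willmore spheres}\label{s:willmore}

\subsection{The self-intersection number}
We first identify the invariant $\ell$ for surfaces in $S^4$.

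\begin{lemma}\label{l:q}
Let $\mathrm{Re}\,\Phi$ be a minimal sphere with $n$ planar ends in $\R^4$, and let $f$ be its
isotropic curve. If $f$ is degenerate, then $\phi_\Phi$ has $|q|=n-1$. If $f\in\NN_{n,\ell}$, then
$q=\varepsilon\ell$, where the sign $\varepsilon$ depends only on the choice of orientations.
\end{lemma}

\begin{proof}
The Gauss map $[\Phi']$ takes values in a quadric surface $\CP^1\times\CP^1$. Let $\delta_1$ and
$\delta_2$ be the degrees of its two components. Since $d\Phi$ has $n$ double poles and no zeros,
$\delta_1+\delta_2=2n-2$. The total normal curvature of $\mathrm{Re}\,\Phi$ is
$2\pi(\delta_1-\delta_2)$, up to a fixed sign \cite{HO}. The normal curvature form is conformally
invariant, so $2q=\varepsilon(\delta_1-\delta_2)$.

If $f$ is degenerate, then $\Phi$ lies in a totally null affine plane. One component of the Gauss
map is then constant, and $|q|=n-1$.

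Suppose that $f$ is nondegenerate. The points of $\Q_4\setminus\mathcal A$ are the 2-planes
complementary to the 2-plane $P_\infty$, that is, the graphs of $2\times2$ matrices. In these
terms, the components of the Gauss map are the kernel and the image of $\Phi'$. The first of them
is the projection of $f^\sharp$ from the line $\mathbb P(P_\infty)\subset\CP^3$.

The curve $f^\sharp$ does not meet this line. Indeed, the tangent line of $f$ at $t$ consists of
2-planes containing $f^\sharp(t)$. If $f^\sharp(t)\subset P_\infty$, this tangent line would lie
in $\mathcal A$, contrary to Lemma \ref{l:chart}. Thus $\delta_1=d_1=n-1+\ell$, and
$\delta_2=n-1-\ell$.
\end{proof}

\subsection{The classification}

\begin{thmx}\label{thm:willmore}
\begin{enumerate}
\item Two Willmore spheres in $S^3$ are in the same deformation class if and only if they have the
same energy. The classes are thus labelled by the energies $4\pi n$, with $n\ge1$ and
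$n\ne2,3,5,7$.
\item Two Willmore spheres in $S^4$ are in the same deformation class if and only if they have the
same energy and are regularly homotopic. A Willmore sphere with energy $4\pi n$ and invariant $q$
exists if and only if
\[
 n=|q|+1\qquad\text{or}\qquad n\ge2|q|+4.
\]
\end{enumerate}
\end{thmx}

\begin{proof}
The energy is continuous and takes values in $4\pi\mathbb Z$, so it is constant on a deformation
class. The same is true of $q$.

For the converse, we may restrict to conformal immersions of $\CP^1$. This follows from the
uniformization theorem and the connectedness of the group of orientation preserving
diffeomorphisms of $S^2$ \cite{Sm2}. The immersions with $n=1$ parametrize round spheres. They
form one orbit of the identity component of the M\"obius group of $S^m$. So let $n\ge2$.

\vskip0.1cm
\noindent\textit{Spheres of minimal type.} Suppose that $m=3$, or that $m=4$ and $n>|q|+1$. By
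Section \ref{ss:will}, the immersions with the given invariants are of the form $A\,\phi_\Phi$
with $A\in\SO(m+1)$. By Lemmas \ref{l:chart} and \ref{l:q}, $\Phi$ runs exactly over the curves
transverse to $\mathcal A$ in $\NN_n$, or in $\NN_{n,\varepsilon q}$, respectively.

Transversality is a Zariski open condition, and by Lemma \ref{l:chart} it holds somewhere on each
orbit. By Theorem \ref{thm:irr}, these curves form a path connected set. This set is nonempty
precisely when $n\ge4$ and $n\ne5,7$, respectively when $n\ge2|q|+4$. Since $\SO(m+1)$ is
connected and $\phi_\Phi$ depends continuously on $\Phi$, the assertions follow in this case.

\vskip0.1cm
\noindent\textit{Spheres of twistor type.} Suppose that $m=4$ and $n=|q|+1\ge2$. Let
$h:\CP^1\to\CP^3$ be a holomorphic map of degree $\delta$ such that $\pi\circ h$ is an immersion.
The horizontal distribution of $\pi$ is the contact distribution, whose quotient bundle is
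$\OO(2)$. So its pullback by $h$ has degree $4\delta-2\delta=2\delta$. This pullback is the sum of
the tangent and normal bundles of $\pi\circ h$. Hence $q=\delta-1$, up to a fixed sign.

The antipodal map of $S^4$ reverses the orientation and so changes the sign of $q$. Therefore $q$
determines both the degree $\delta=n$ and the sign in $\phi=\pm\,\pi\circ h$.

The holomorphic maps of degree $n$ form a connected manifold $\mathcal M$. The map $\pi\circ h$
fails to be immersive at $t$ exactly when the horizontal part of $h'(t)$ vanishes. Evaluation of
the 1-jet at $t$ is a submersion on $\mathcal M$. So such pairs $(t,h)$ form a closed submanifold
of real codimension four in $\CP^1\times\mathcal M$. Its dimension is $\dim_\R\mathcal M-2$. By
transversality, the complement of its image in $\mathcal M$ is nonempty and path connected. This
finishes the proof.
\end{proof}

\begin{remark}
The proof shows that the minimal spheres with $n$ planar ends in $\R^3$, for $n\ge4$ and
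$n\ne5,7$, form up to translation a connected complex manifold of dimension $n+3$. Discounting
reparametrizations, rotations and dilations leaves $2n-4$ real parameters. For even $n\le14$, this
is the dimension found in \cite{KS}.
\end{remark}

\begin{ex}
For $j\ge0$, the curve $[1,t^{j+1},t^{j+2},t^{2j+3}]$ is a Legendre curve for a suitable
symplectic form, and it has $R_1=j\,(0)+j\,(\infty)$ and $R_2=0$ (cf. \cite{Br2019}). It is the
associate of an isotropic $W$-curve of degree $2j+4$, in the terminology of \cite{MN}. By
Theorem \ref{thm:umbilics}, this curve gives the only Goursat class whose umbilic divisor is
$j\,(0)+j\,(\infty)$. By Theorem \ref{thm:willmore}, every Willmore sphere in $S^3$ of energy
$4\pi(2j+4)$ can be deformed, through Willmore spheres, into one coming from this curve. Likewise,
every Willmore sphere in $S^3$ of energy $36\pi$ can be deformed into one coming from the curve of
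Example \ref{ex:count}.
\end{ex}

\end{document}
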